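\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Tlemma}[theorem]{Technical Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbf{K}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\bit}{bit}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Elim}{Elim}
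\DeclareMathOperator{\Prod}{Prod}

\title{A short proof of an elementary recursive bound for the
Positivstellensatz and Hilbert's 17th problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the degree bounds of Lombardi, Perrucci and Roy for
the Positivstellensatz and Hilbert's 17th problem, and we lower their tower of
five exponentials to a tower of four. If a system of sign conditions on $s$
polynomials of degree at most $d$ in $k$ variables has no real solution, we
construct an algebraic certificate of this fact of degree at most
$$
2^{2^{\left(s^{2^k}\max\{2,d\}^{16^k\bit(d)}\right)}}.
$$
The construction works over any ordered field. It rests on two operations on
certificates, case distinction and adjunction of a root, and on a bound for
the number of these operations needed to carry out the proof of Sturm's
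theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

In what follows $\K$ is an ordered field, $\R$ is a real closed ordered
extension of $\K$, and $x=(x_1,\dots,x_k)$ with $k\ge1$. We write $\deg$ for
the total degree, with $\deg 0=0$. For a polynomial $F$ in a distinguished
variable $y$, coefficients and derivatives are taken with respect to $y$, and
$c_F$ is the leading coefficient. The number of binary digits of an integer
$d\ge0$ is $\bit(d)$, with $\bit(0)=1$.

\subsection{Hilbert's 17th problem}

Answering a question of Hilbert, Artin \cite{Artin} showed that a polynomial
which is nonnegative on $\mathbb{R}^k$ is a sum of squares of rational
functions. We are concerned with bounding the degrees of these rational
functions in terms of $k$ and of the degree of the polynomial only. Such a
bound follows from a bound for the Positivstellensatz.

\subsection{Positivstellensatz}

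We use the notions of incompatibility and of degree from \cite{LPR}.

\begin{definition}
A \emph{system of sign conditions}, or simply a \emph{system}, is a triple
$\cF=[\cF_{\ne},\cF_{\ge},\cF_{=}]$ of finite subsets of $\K[x]$. It stands
for the conditions $P\ne0$, $P\ge0$ and $P=0$ on the members of the three sets
respectively. It is \emph{unrealizable} if no point of $\R^k$ satisfies it.
The number of polynomials in $\cF$, counted up to sign, is $\#|\cF|$.
\end{definition}

We read $P\le0$ as $-P\ge0$, and a strict inequality as the weak one together
with $P\ne0$. A comma denotes the conjunction of systems.

\begin{definition}
A \emph{positive expression} for $\cF$ is a sum
\begin{equation}\label{eq:pos}
S+\sum_i\omega_iV_i^2N_i+\sum_jW_jZ_j,
\end{equation}
where $S$ is a product of squares of elements of $\cF_{\ne}$, each $N_i$ is a
product of elements of $\cF_{\ge}$, $Z_j\in\cF_{=}$, $\omega_i\in\K$ is
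positive, and $V_i,W_j\in\K[x]$. Empty products are allowed. The summands
other than $S$ are its \emph{components}, and its \emph{degree} is the largest
degree of a summand. An \emph{incompatibility} of $\cF$ is a positive
expression which is equal to the zero polynomial.
\end{definition}

\begin{example}\label{ex:trivial}
A false condition on a constant has an incompatibility of degree $0$. If a
system fixes the sign of $P$ and also contains a condition on $P$ or $-P$
which this sign violates, then $P^2-P^2=0$ is an incompatibility.
\end{example}

A positive expression takes a positive value at every solution of $\cF$, so a
system with an incompatibility is unrealizable. The Positivstellensatz of
Krivine \cite{Kri} and Stengle \cite{Ste} is the converse.

\subsection{Earlier constructive proofs and degree bounds}

The arguments of Artin, Krivine and Stengle give no explicit bound. Lombardi
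\cite{Lom1,Lom2} proved the Positivstellensatz constructively, by turning each
step of a quantifier elimination into an operation on incompatibilities. His
bound is a tower of exponentials whose height grows with $k$. The underlying
principle, that a tree of case distinctions and adjunctions of new elements
can be contracted to one identity, was developed by Coste, Lombardi and Roy
\cite{CLR}. In the other direction, Grigoriev and Vorobjov \cite{GV} gave a
lower bound which is exponential in $k$.

The first elementary recursive bound is due to Lombardi, Perrucci and Roy
\cite[Theorem 1.4.2]{LPR}. For $s$ polynomials of degree at most $d$ it is
\begin{equation}\label{eq:LPR}
2^{2^{\left(2^{\max\{2,d\}^{4^k}}+s^{2^k}\max\{2,d\}^{16^k\bit(d)}\right)}}.
\end{equation}
They translate into operations on incompatibilities the Intermediate Value
Theorem, Laplace's proof of the Fundamental Theorem of Algebra, the
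factorization into real irreducible factors, two diagonalizations of Hermite's
quadratic form, Sylvester's inertia law and Thom's lemma. They also use the
effective Hilbert Nullstellensatz. We know of no other proof of an elementary
recursive bound.

One of the five exponentials in \eqref{eq:LPR} comes from Laplace's proof.
Partly for this reason, Perrucci and Roy \cite{PR2}, building on Eisermann
\cite{Eis}, used Cauchy indices and subresultants to derive the Fundamental
Theorem of Algebra in degree $d$ from the Intermediate Value Theorem in degree
$d^2$. We use these two tools as well, but we bypass the Fundamental Theorem
of Algebra.

\subsection{Our results}

We prove that \eqref{eq:LPR} holds even without the summand
$2^{\max\{2,d\}^{4^k}}$.

\begin{theorem}[Positivstellensatz with four exponentials]\label{th:main}
Let $\cF$ be an unrealizable system in $\K[x_1,\dots,x_k]$ with $\#|\cF|=s$,
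whose polynomials have degree at most $d$. Then one can compute an
incompatibility of $\cF$ of degree at most
$$
2^{2^{\left(s^{2^k}\max\{2,d\}^{16^k\bit(d)}\right)}}.
$$
\end{theorem}

Here a computation consists of arithmetic operations and sign tests in $\K$.
The Real Nullstellensatz is the special case $P\ne0$, $P_1=\dots=P_s=0$, with
$s+1$ in place of $s$. For Hilbert's problem we obtain the following.

\begin{theorem}[Hilbert's 17th problem with four exponentials]\label{th:17}
Let $P\in\K[x_1,\dots,x_k]$ have degree $d\ge2$ and be nonnegative on $\R^k$.
Then $P=\sum_i\omega_iP_i^2/Q^2$ with positive $\omega_i\in\K$ and
$P_i,Q\in\K[x]$, where every zero of $Q$ in $\R^k$ is a zero of $P$, and
$$
\deg P_i^2,\ \deg Q^2\ \le\ 2^{2^{\left(1+d^{16^k\bit(d)}\right)}}.
$$
\end{theorem}

This implies the bound of \cite[Theorem 1.4.4]{LPR} for all $d$ and $k$ (see
Remark \ref{rem:compare}).

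As in \cite{LPR}, we eliminate the variables one at a time, using subresultants
and sign determination. Three things make the proof short.
\begin{itemize}
\item \emph{Polynomials are only partly factored.} We work with finitely many
formal points, and we split off a linear factor only when the remaining
cofactor has odd degree or has the wrong sign at one of these points. When the
process stops, the cofactors may still have real roots. But they behave at our
points as if they had none, and this suffices for the proof of Sturm's theorem.
\item \emph{A real point is available.} By induction on $k$, we only have to
treat sign conditions on the parameters which hold at some $a\in\R^{k-1}$.
Subresultants and Thom's lemma are then used at $a$, as ordinary statements
about $\R[y]$, and need no translation into identities.
\item \emph{Only one quantity is estimated.} Each of our two operations
increases $\log_2\log_2$ of the degree by a small amount. So it is enough to
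count the operations along a branch of a tree.
\end{itemize}
The branches have doubly exponential length in $k$, and the passage from
length to degree adds the other two exponentials.

The two operations are not new in themselves. Case distinction comes from
\cite{Lom1,Lom2} (see also \cite[Section 2.1.3]{LPR}). Adjunction of a root is
a quantitative form of the descent of Artin and Schreier \cite{AS}, and is a
variant of \cite[Theorem 3.1.3]{LPR}. We prove both, together with the
classical facts that we need on subresultants and signs. No result of
\cite{LPR} is assumed.

\subsection{Organization of the paper}

Sections \ref{sec:cases} and \ref{sec:root} contain the two operations.
Section \ref{sec:chains}, which is independent of them, constructs Sturm chains
of small degree depending on parameters. Section \ref{sec:elim} is the heart of
the paper: it combines these tools to eliminate one variable. Section
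\ref{sec:main} deduces Theorems \ref{th:main} and \ref{th:17}. The numerical
inequalities are checked in the annex.

\section{Reasoning with incompatibilities}\label{sec:cases}

In this section $v$ is any finite list of variables, and all systems are in
$\K[v]$. No estimate depends on the number of variables.

\subsection{Case distinction}

\begin{definition}
For an integer $\ell\ge0$, a system is \emph{refuted at level $\ell$} if it has
an incompatibility of degree at most $2^{2^\ell}$.
\end{definition}

Raising the level by one squares the degree bound. We use the following facts
without further mention. An incompatibility remains valid when conditions or
variables are added to the system. An incompatibility of $(\cF,\ P\le0)$ is
also one of $(\cF,\ P<0)$ and of $(\cF,\ P=0)$. The product of two positive
expressions of degrees at most $\delta_1$ and $\delta_2$ expands to a positive
expression of degree at most $\delta_1+\delta_2$.

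\begin{lemma}[Case distinction]\label{lem:cases}
If $(\cF,\ P>0)$, $(\cF,\ P<0)$ and $(\cF,\ P=0)$ are refuted at level $\ell$,
then $\cF$ is refuted at level $\ell+2$.
\end{lemma}

\begin{proof}
Let $\delta=2^{2^\ell}$. We may assume $0\notin\cF_{\ne}$. If $P\in\K$, the
incompatibility for the true sign of $P$ is, up to a positive scalar, an
incompatibility of $\cF$. So let $\deg P\ge1$.

In the first two incompatibilities, move to the right the components in which
the new inequality is used an odd number of times. They become
$$
S_1P^{2e_1}+T_1=-M_1P,\qquad S_2P^{2e_2}+T_2=M_2P,
$$
where $S_1,S_2$ are products of squares of elements of $\cF_{\ne}$, and
$T_1,T_2,M_1,M_2$ are sums of components for $\cF$. Multiplying them and
moving $-M_1M_2P^2$ to the left gives $SP^{2e}+T=0$, with $S$ and $T$ of the
same kind and all summands of degree at most $2\delta$. In particular
$e\le\delta$.

The third incompatibility reads $\Sigma=WP$, where $\Sigma$ is a positive
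expression for $\cF$ of degree at most $\delta$, and $\deg W\le\delta$. Hence
$$
S\Sigma^{2e}+W^{2e}T=W^{2e}(SP^{2e}+T)=0
$$
is an incompatibility of $\cF$ of degree at most
$2\delta+2\delta^2\le\delta^4$.
\end{proof}

\subsection{The rule of signs}

A \emph{sign condition} on a finite set of polynomials is a map from this set
to $\{-1,0,1\}$. We identify it with the system which prescribes these signs.

\begin{notation}\label{not:signs}
Fix a sign condition $\cG$ in $\K[v]$ and an integer $\Delta$. A polynomial $P$
in the domain of $\cG$ is called \emph{signed}, and $[P]$ is its prescribed
sign. A \emph{signed product} is an expression $A=\omega P_1\cdots P_r$ of
degree at most $\Delta$, with $\omega\in\K$, $r\ge0$ and all $P_i$ signed. We
put $[A]=\sign(\omega)[P_1]\cdots[P_r]$.

We write $A\equiv B$ if $A-B$ is a sum of terms $WZ$ with $Z$ signed, $[Z]=0$
and $\deg WZ\le\Delta$. We use this notation both in $\K[v]$ and in
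$\K[v][y]$, where $y$ is a new variable.
\end{notation}

Congruences are preserved by $\K$-linear combinations, by differentiation with
respect to $y$, and by substitution of a variable of $v$ for $y$.

\begin{lemma}[Rule of signs]\label{lem:signs}
Suppose that $\cG$ has no incompatibility of degree at most $2\Delta$. Then the
following hold for signed products.
\begin{enumerate}
\item If $A_1+\dots+A_r\equiv0$ and all $[A_i]\ge0$, then all $[A_i]=0$.
\item If $A\equiv B$, then $[A]=[B]$. In particular, a signed constant has its
true sign.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1, suppose that $[A_1]=1$, and let $\omega$ be the scalar factor of
$A_1$. Multiply the identity behind the congruence by $A_1/\omega^2$. The first
term becomes a product of squares of elements of $\cG_{\ne}$. Every other
nonzero term becomes a positive scalar times a product of elements of
$\cG_{\ge}$, or a multiple of an element of $\cG_{=}$. This is an
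incompatibility of degree at most $2\Delta$. For item 2, if $[A]>[B]$ then
$A+(-B)\equiv0$ contradicts item 1.
\end{proof}

\section{Adjunction of a root}\label{sec:root}

A polynomial without real roots has even degree, and has everywhere the sign of
its leading coefficient. Theorem \ref{th:root} is the version of this fact for
incompatibilities. It is used once, in the proof of Theorem \ref{th:block}.

\subsection{Pseudo-division}

\begin{remark}\label{rem:div}
Let $f,V\in\K[v][y]$ with $\deg_yf=n\ge1$ and $\deg_yV<n+j$. A step of
pseudo-division multiplies the dividend by $c_f$ and cancels one power of $y$
with a multiple of $f$. This raises the total degree by at most $\deg f$. After
$j$ steps we get
$$
c_f^{\,j}V=Qf+G,\qquad \deg_yG<n,
$$
where the three terms have degree at most $\deg V+j\deg f$. We call $G$ the
\emph{remainder} of $c_f^{\,j}V$.
\end{remark}

\subsection{The descent}

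\begin{theorem}[Adjunction of a root]\label{th:root}
Let $\cF$ be a system in $\K[v]$. Let $f\in\K[v][y]$ be nonzero, with
$\deg_yf=n$, $\deg f\le2^{2^\ell}$ and leading coefficient $c\in\cF_{\ne}$.
Suppose that $(\cF,\ f=0)$ is refuted at level $\ell$ in $\K[v][y]$.
\begin{enumerate}
\item If $n$ is odd, then $\cF$ is refuted at level $\ell+3n+1$ in $\K[v]$.
\item If $n$ is even, then $(\cF,\ cf\le0)$ is refuted at level $\ell+3n+1$ in
$\K[v][y]$.
\end{enumerate}
\end{theorem}

We reduce the incompatibility modulo $f$ and apply induction to the quotient.
A preliminary multiplication by $1+y^{2n-2}$ forces this quotient to have
degree exactly $n-2$, so its lower coefficients need not be examined.

\begin{proof}
Let $\delta=2^{2^\ell}$, so that $n\le\delta$. We use induction on $n$. For
$n=0$, the identity $c^2+(-cf)=0$ is an incompatibility of degree at most
$2\delta\le\delta^2$.

Let $n\ge1$. By hypothesis, some sum \eqref{eq:pos} of degree at most $\delta$
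is a multiple of $f$, where $S,N_i,Z_j$ come from $\cF$ and
$V_i,W_j\in\K[v][y]$. Discard its zero components and multiply it by
$c^{2\delta}(1+y^{2n-2})$. By Remark \ref{rem:div}, the polynomials
$$
c^{\delta}V_i,\qquad c^{\delta}y^{n-1}V_i,\qquad c^{2\delta}(1+y^{2n-2})W_j
$$
have remainders $A_i$, $B_i$, $C_j$ of degree less than $n$ in $y$. So for some
$g\in\K[v][y]$,
\begin{equation}\label{eq:fg}
fg=c^{2\delta}S+c^{2\delta}Sy^{2n-2}+\sum_i\omega_i(A_i^2+B_i^2)N_i
+\sum_jC_jZ_j.
\end{equation}
The right side is a positive expression for $\cF$ of degree at most
$\delta+2n+2\delta^2\le\delta^4$, and its degree in $y$ is at most $2n-2$. If
$n=1$, this forces $g=0$, and \eqref{eq:fg} refutes $\cF$ at level $\ell+2$.

Let $n\ge2$. Then $\deg_yg\le n-2$ and $\deg g\le\delta^4$. Let $\gamma$ be the
coefficient of $y^{n-2}$ in $g$, and let $a_i,b_i$ be the coefficients of
$y^{n-1}$ in $A_i,B_i$. Comparing the coefficients of $y^{2n-2}$ in
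\eqref{eq:fg} gives
\begin{equation}\label{eq:top}
c\gamma=c^{2\delta}S+\sum_i\omega_i(a_i^2+b_i^2)N_i,
\end{equation}
again a positive expression of degree at most $\delta^4$. If $\gamma$ is the
zero polynomial, this refutes $\cF$ and we are done. Otherwise, \eqref{eq:top}
refutes $(\cF,\ \gamma=0)$ at level $\ell+2$, and \eqref{eq:fg} refutes
$(\cF,\ \gamma\ne0,\ g=0)$ at level $\ell+2$. We apply the induction hypothesis
to $g$ and the system $(\cF,\ \gamma\ne0)$. It gives a refutation at level
$\ell'=\ell+3n-3\ge\ell+3$.

If $n$ is odd, the system so refuted is $(\cF,\ \gamma\ne0)$. Lemma
\ref{lem:cases}, applied to $\gamma$, refutes $\cF$ at level $\ell'+2$.

If $n$ is even, it is $(\cF,\ \gamma\ne0,\ \gamma g\le0)$. On the other hand,
substituting \eqref{eq:fg} and \eqref{eq:top} in the first product of
$$
(c\gamma)(fg)+(-cf)(\gamma g)=0
$$
refutes $(\cF,\ cf\le0,\ \gamma g\ge0)$ at level $\ell+3$. Lemma
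\ref{lem:cases}, applied to $\gamma g$ and then to $\gamma$, refutes
$(\cF,\ cf\le0)$ at level $\ell'+4=\ell+3n+1$.
\end{proof}

\section{Sturm chains with parameters}\label{sec:chains}

This section involves no incompatibilities. We show that Euclid's algorithm, at
any value of the parameters, is described by identities taken from a fixed
short list. Theorem \ref{th:chains} is the only result needed later, apart from
the numerical inequalities.

\subsection{Subresultants}

Let $f,g$ be polynomials in $y$ over a commutative ring, with
$\deg_yg<\deg_yf=n$. For $0\le j<n$, form a square matrix with one row for each
polynomial $H$ in the list
$$
y^if\quad(0\le i<n-1-j),\qquad y^ig\quad(0\le i<n-j).
$$
This row consists of the coefficients of $y^{2n-2-j},\dots,y^{j+1}$ in $H$,
followed by $H$ itself. The determinant is the \emph{subresultant} $S_j(f,g)$.
Thus $S_{n-1}(f,g)=g$.

Expanding the last column in powers of $y$ shows that $\deg_yS_j(f,g)\le j$.
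It also shows that each coefficient is a determinant with $n-1-j$ rows of
coefficients of $f$ and $n-j$ rows of coefficients of $g$. So for
$f,g\in\K[v][y]$,
\begin{equation}\label{eq:degS}
\deg S_j(f,g)\le(n-1)\deg f+n\deg g.
\end{equation}
We need only the following part of the classical theory (see \cite{BT} and
\cite[Section 8.3]{BPR}).

\begin{lemma}\label{lem:subres}
Over a field, let $R_0=f$, $R_1=g$ and $R_{l+1}=\Rem(R_{l-1},R_l)$ as long as
$R_l\ne0$. Each nonzero $R_l$ with $l\ge1$ is a nonzero scalar multiple of
$S_j(f,g)$, where $j=\deg R_{l-1}-1$.
\end{lemma}

\begin{proof}
Let $j<q=\deg g$. We claim that $S_j(f,g)$ and $S_j(g,R_2)$ agree up to a
nonzero scalar. Take the rows $y^if$ with $i\ge q-j$ in order of decreasing
degree. Each in turn is the only row with a nonzero entry in the first column,
so it can be deleted together with that column. Next, subtracting combinations
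of the rows $y^ig$ replaces each remaining row $y^if$ by $y^iR_2$. Finally, the
rows $y^ig$ with $i\ge q-1-j$ can be deleted in the same way as before. Up to
the order of its rows, what remains is the matrix of $S_j(g,R_2)$.

For $j=\deg R_{l-1}-1$, repeated use of the claim leads from $S_j(R_0,R_1)$ to
$S_j(R_{l-1},R_l)=R_l$.
\end{proof}

\subsection{Chains of small degree}

\begin{notation}
From here to the end of Section \ref{sec:elim}, $u$ is a list of $k-1$
variables, $\lambda\ge2$ is an integer, and
$$
d=2^\lambda-1,\qquad \Delta=16^\lambda,\qquad N=d(d+1)(d+2)(4d+1)^\lambda.
$$
\end{notation}

\begin{Tlemma}\label{tl:one}
The following inequalities hold.
\begin{enumerate}
\item $2d(d+2)(\lambda d+d-1)<\Delta$.
\item $2d(4d+1)^\lambda\,2^{7\lambda}\le2^{7\lambda^2}$.
\item $6N^2+(3d+1)N+\lambda+2\le2^{8\lambda^2-1}$.
\end{enumerate}
\end{Tlemma}

The proof is in Section \ref{sec:annex}.

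\begin{definition}
A polynomial $p\in\K[u][y]$ is \emph{regular} if $\deg_yp=\deg p\ge1$. Its
leading coefficient is then in $\K$, and its derivative is regular or a nonzero
constant. A \emph{block} is a set $\cD$ of at most $2d$ regular polynomials of
degree at most $d$ which contains the nonconstant derivatives of its elements.
We write $\Prod(\cD)$ for the set of products
$p_1^{e_1}\cdots p_\lambda^{e_\lambda}$ with $p_i\in\cD$ and
$e_i\in\{0,1,2\}$.
\end{definition}

There are at most $2d(4d+1)^\lambda$ pairs $(f,h)\in\cD\times\Prod(\cD)$.

\begin{theorem}[Sturm chains]\label{th:chains}
For every block $\cD$ there is a set $\cC(\cD)\subset\K[u]$, of at most
$2^{7\lambda^2}$ polynomials of degree less than $\Delta$, with the following
property. Let $a\in\R^{k-1}$, $f\in\cD$ and $h\in\Prod(\cD)$. Then there are
nonzero $F_0=f,F_1,\dots,F_r\in\K[u][y]$ of strictly decreasing degrees in $y$
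and, with $F_{-1}=f'h$ and $F_{r+1}=0$, identities
\begin{equation}\label{eq:chain}
\alpha_jF_{j-1}=Q_jF_j+\beta_jF_{j+1}+E_j\qquad(0\le j\le r)
\end{equation}
in $\K[u][y]$, such that:
\begin{enumerate}
\item the leading coefficients of $F_0,\dots,F_r$ are in $\cC(\cD)$ and do not
vanish at $a$;
\item $\alpha_j$ and $\beta_j$ are products of elements of $\cC(\cD)$ which do
not vanish at $a$, and $\alpha_0=\beta_0=1$;
\item the nonzero coefficients of $E_j$ are in $\cC(\cD)$ and vanish at $a$;
\item the $F_j$ and the four terms of \eqref{eq:chain} have degree less than
$\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $(f,h)$ and divide: $f'h=Q_0f+g$ with $\deg_yg<\deg_yf$. As $f$ is regular,
the division does not raise the total degree, so $\deg g\le2\lambda d+d-1$. By
\eqref{eq:degS}, every $S_j(f,g)$ has degree at most $m=2d(\lambda d+d-1)$.

A \emph{truncation} of a polynomial is obtained by dropping its terms, if any,
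above some degree in $y$. Let $\cS$ consist of $f$ and the nonzero truncations
of the $S_j(f,g)$. Then $\#\cS\le1+d(d+1)/2<4^\lambda$. For $A,B,C\in\cS$
define $G=G(A,B)$ and $E=E(A,B,C)$ by
\begin{equation}\label{eq:GE}
c_B^{\,d}A=QB+G,\qquad c_CG=\beta C+E.
\end{equation}
Here $G$ is the remainder from Remark \ref{rem:div}, or $G=0$ if $\deg_yB=0$,
and $\beta$ is the coefficient of $G$ in degree $\deg_yC$. The elements of
$\cS$ and the polynomials $G$ and $E$ have degree at most $(d+2)m$. There are
at most $(\#\cS+1)^3\le2^{6\lambda}$ of them, each with at most $2^\lambda$
nonzero coefficients. Let $\cC(\cD)$ be the set of all these coefficients, for
all pairs $(f,h)$. Its degrees and its size are as stated, by Technical Lemma
\ref{tl:one}.

Now let $R_0,\dots,R_r$ be the nonzero terms of the remainder sequence of
$f(a,y)$ and $g(a,y)$. Subresultants commute with the substitution $u=a$. So by
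Lemma \ref{lem:subres}, for $1\le j\le r$ some subresultant of $f$ and $g$
specializes to a nonzero multiple of $R_j$; for $j=1$ it is $g$ itself. Let
$F_j$ be its truncation in degree $\deg R_j$. This gives item 1. For $j=0$ we
take $E_0=g-F_1$.

For $1\le j\le r$, the polynomial $G=G(F_{j-1},F_j)$ specializes to a nonzero
scalar times $\Rem(R_{j-1},R_j)$. If $j=r$, it vanishes at $a$, and the first
identity in \eqref{eq:GE} is \eqref{eq:chain} with $\beta_r=1$ and $E_r=G$. If
$j<r$, it specializes to a nonzero multiple of $F_{j+1}(a,y)$. So for
$(A,B,C)=(F_{j-1},F_j,F_{j+1})$ we have $\beta(a)\ne0$ and $E(a,y)=0$, and we
take for \eqref{eq:chain} the identity
$$
c_Cc_B^{\,d}A=c_CQB+\beta C+E.
$$
In every case the terms have degree at most $(d+2)m<\Delta$.
\end{proof}

\section{Elimination of one variable}\label{sec:elim}

Suppose that a sign condition holds nowhere on the line above a point
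$a\in\R^{k-1}$. We refute it, using as additional hypotheses the signs at $a$
of a fixed family in $\K[u]$. After recalling two classical tools, we treat a
block, and then an arbitrary family. Only Theorem \ref{th:elim} is used in
Section \ref{sec:main}.

\subsection{Cauchy index and sign determination}

\begin{definition}\label{def:ind}
Let $p,q\in\R[y]$ with $p\ne0$, and let $b\in\R$ be a root of $p$ of
multiplicity $\mu$. If $q$ vanishes at $b$ to an order $\nu$ with $0\le\nu<\mu$
and $\mu-\nu$ odd, put
$$
\Ind_b(q/p)=\sign\bigl(p^{(\mu)}(b)\,q^{(\nu)}(b)\bigr).
$$
Otherwise put $\Ind_b(q/p)=0$. The \emph{Cauchy index} $\Ind(q/p)$ is the sum of
these numbers over the distinct roots of $p$ in $\R$.
\end{definition}

The index counts the poles at which $q/p$ changes sign, with the direction of
the change, so it is unaffected by adding a polynomial to $q/p$. We have
\begin{align}
\Ind(p'q/p)&=\sum_{p(b)=0}\sign q(b),\label{eq:tarski}\\
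\Ind(q/p)+\Ind(p/q)&=\tfrac12\bigl(\sign(pq)(+\infty)-\sign(pq)(-\infty)\bigr)
\qquad(q\ne0).\label{eq:inv}
\end{align}
Indeed, the polar part of $p'q/p$ at $b$ is $\mu\,q(b)/(y-b)$. The left side of
\eqref{eq:inv} counts each sign change of $pq$ once, as $1$ if it is upwards
and as $-1$ if it is downwards.

The next lemma belongs to the theory of sign determination (see \cite{BKR},
\cite[Section 10.3]{BPR} and \cite{PR1}).

\begin{lemma}\label{lem:signdet}
Consider two lists, each of at most $d$ sign conditions on a finite set $\cD$.
Suppose that for all $p_i\in\cD$ and $e_i\in\{0,1,2\}$, the sum of
$\rho(p_1)^{e_1}\cdots\rho(p_\lambda)^{e_\lambda}$ over the entries $\rho$ is
the same for both lists. Then the lists agree up to order.
\end{lemma}

\begin{proof}
Let $w(\rho)$ be the difference of the multiplicities of $\rho$ in the two
lists, and suppose that $w\ne0$. Its support has fewer than $2^{\lambda+1}$
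elements. Given two or more sign conditions, we can prescribe one value
$\rho(p)$ so as to keep at least one and at most half of them. Hence at most
$\lambda$ prescriptions single out an element $\rho_0$ of the support. The
indicator function of each prescription is a polynomial of degree at most $2$
in $\rho(p)$. Let $\chi$ be the product of these functions. Then
$\sum_\rho w(\rho)\chi(\rho)=w(\rho_0)\ne0$, whereas this sum is zero by
hypothesis.
\end{proof}

\subsection{Sign conditions on a block}

\begin{theorem}[Elimination for a block]\label{th:block}
Let $\cD$ be a block, let $a\in\R^{k-1}$, and let $\tau$ be the sign condition
on $\cC(\cD)$ which holds at $a$. Let $\sigma$ be a sign condition on $\cD$
which holds at no point $(a,b)$ with $b\in\R$. Then $(\tau,\sigma)$ is refuted
at level $2^{8\lambda^2-1}$.
\end{theorem}

We first construct a tree, then refute its leaves, and then prove the theorem.

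For each $(f,h)\in\cD\times\Prod(\cD)$, choose a chain $F_0,\dots,F_r$ at $a$
by Theorem \ref{th:chains}. Let $\cT\subset\K[u][y]$ be the set of all members
of these chains. It contains $\cD$. The degrees in $y$ decrease along a chain,
so
\begin{equation}\label{eq:N}
\sum_{F\in\cT}(\deg_yF+1)\le2d(4d+1)^\lambda\,\frac{(d+1)(d+2)}2=N.
\end{equation}

\paragraph{The tree.}
A node carries variables $t=(t_0,\dots,t_n)$, our formal points, and a sign
condition $\cG$ in $\K[u,t]$, for which we use Notation \ref{not:signs}. For
each $F\in\cT$ it also carries a set $I_F\subset\{1,\dots,n\}$ and a
\emph{cofactor} $F^*\in\K[u,t][y]$ with leading coefficient $c_F$, such that
\begin{equation}\label{eq:fact}
\begin{gathered}
F\equiv F^*\prod_{j\in I_F}(y-t_j),\\
\deg_yF^*+\#I_F=\deg_yF,\qquad \deg F^*+\#I_F\le\deg F.
\end{gathered}
\end{equation}
We write $F(t_i)$ for the result of substituting $t_i$ for $y$.

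At the initial node, $n=0$ and $\cG$ is $(\tau,\sigma)$ with $y$ renamed $t_0$.
All $I_F$ are empty and $F^*=F$. Note that $\tau$ gives each $c_F$ a nonzero
sign. A node is extended by the first of the following rules which applies.
\begin{description}
\item[Split.] If one of the polynomials $t_i-t_j$, $F^*(t_i)$ or $F^{(e)}(t_i)$,
with $F\in\cT$ and $0\le e\le\deg_yF$, is not yet signed, choose one. Create
three children, one for each of its signs.
\item[Adjoin.] If for some $F\in\cT$ the degree $\deg_yF^*$ is odd, or
$[F^*(t_i)]\ne[c_F]$ for some $i$, choose one such $F$. Create one child, with
a new variable $t_{n+1}$ and the new condition $F^*(t_{n+1})=0$. Add $n+1$ to
$I_F$ and replace $F^*$ by $\bigl(F^*(y)-F^*(t_{n+1})\bigr)/(y-t_{n+1})$.
\end{description}
The second rule never selects a cofactor of degree $0$ in $y$, since such a
cofactor is $c_F$ itself. It preserves \eqref{eq:fact}, because the product
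there changes by a multiple of $F^*(t_{n+1})$ of degree at most $\deg F$.

By \eqref{eq:N}, along a branch there are fewer than $N$ adjunctions, at most
$N$ formal points, at most $N$ cofactors in all, and at most $N$ derivatives.
Hence there are at most $3N^2$ splits, and the tree is finite. At a leaf, all
the polynomials listed in the first rule are signed, and
\begin{equation}\label{eq:leaf}
\deg_yF^*\text{ is even and }[F^*(t_i)]=[c_F]\quad
\text{for all }F\in\cT\text{ and all }i.
\end{equation}

\begin{lemma}\label{lem:leaf}
The sign condition $\cG$ at a leaf has an incompatibility of degree at most
$2\Delta$.
\end{lemma}

\begin{proof}
Suppose not. Then the rule of signs (Lemma \ref{lem:signs}) applies. We shall
find a point $(a,b)$ at which $\sigma$ holds.

\medskip\noindent\emph{Step 1: a model with integer roots.}
Apply the rule of signs to $t_i-t_j=-(t_j-t_i)$ and to
$(t_i-t_j)+(t_j-t_l)+(t_l-t_i)=0$. It shows that $[t_i-t_j]=-[t_j-t_i]$, and
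that the relation $[t_i-t_j]\ge0$ is a total preorder on the indices. So there
are integers $b_0,\dots,b_n$ with $\sign(b_i-b_j)=[t_i-t_j]$. For $F\in\cT$ put
$$
\wt F=[c_F]\prod_{j\in I_F}(y-b_j)\in\mathbb{Z}[y],
$$
and put $\wt0=0$. These polynomials have two properties.
\begin{itemize}
\item[(A)] $\wt F$ and $F(a,y)$ have the same sign at $+\infty$, and the same
sign at $-\infty$.
\item[(B)] For each $i$, the sequences $\bigl([F^{(e)}(t_i)]\bigr)_{e\ge0}$ and
$\bigl(\sign\wt F^{(e)}(b_i)\bigr)_{e\ge0}$ agree up to and including their
first nonzero term.
\end{itemize}
Property (A) holds because $[c_F]=\sign c_F(a)\ne0$ and $\deg_yF^*$ is even.
For (B), let $\mu$ be the multiplicity of $b_i$ as a root of $\wt F$, possibly
zero, and let $J=\{j\in I_F\mid b_j\ne b_i\}$. Since $[t_i-t_j]=0$ for
$j\in I_F\setminus J$, \eqref{eq:fact} gives
$$
F\equiv(y-t_i)^\mu\,F^*\prod_{j\in J}(y-t_j).
$$
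Differentiating and setting $y=t_i$, we get
$$
F^{(e)}(t_i)\equiv0\quad(e<\mu),\qquad
F^{(\mu)}(t_i)\equiv\mu!\,F^*(t_i)\prod_{j\in J}(t_i-t_j).
$$
Now (B) follows from the rule of signs and \eqref{eq:leaf}.

By (B) and Definition \ref{def:ind}, the index at $b_i$ of a quotient of two
polynomials $\wt F$ can be read from the prescribed signs $[F^{(e)}(t_i)]$.

\medskip\noindent\emph{Step 2: Sturm's argument.}
Let $F_0,\dots,F_r$ be the chain chosen for $(f,h)$. We claim that
\begin{equation}\label{eq:sturm}
\Ind\bigl(\wt F_{j+1}/\wt F_j\bigr)=\Ind\bigl(F_{j+1}(a,y)/F_j(a,y)\bigr)
\qquad(0\le j\le r).
\end{equation}
Both sides are zero for $j=r$. Assume \eqref{eq:sturm} for some $j\ge1$. Since
$\tau$ gives the sign $0$ to the coefficients of $E_j$, we have
$$
\alpha_jF_{j-1}\equiv Q_jF_j+\beta_jF_{j+1}.
$$
Let $b_i$ be a root of $\wt F_j$ of multiplicity $\mu$. By (B),
$[F_j^{(e)}(t_i)]=0$ for $e<\mu$. So Leibniz's rule gives
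$$
\alpha_jF_{j-1}^{(e)}(t_i)\equiv\beta_jF_{j+1}^{(e)}(t_i)\qquad(e<\mu).
$$
Put $\varepsilon=[\alpha_j][\beta_j]=\sign(\alpha_j(a)\beta_j(a))=\pm1$. By the
rule of signs, $[F_{j-1}^{(e)}(t_i)]=\varepsilon[F_{j+1}^{(e)}(t_i)]$ for
$e<\mu$. Summing the local indices over the roots of $\wt F_j$, we obtain
$$
\Ind\bigl(\wt F_{j-1}/\wt F_j\bigr)
=\varepsilon\Ind\bigl(\wt F_{j+1}/\wt F_j\bigr).
$$
The same relation holds for the polynomials specialized at $a$, by
\eqref{eq:chain}. Therefore
$\Ind(\wt F_{j-1}/\wt F_j)=\Ind(F_{j-1}(a,y)/F_j(a,y))$. By \eqref{eq:inv} and
(A), this gives \eqref{eq:sturm} for $j-1$. The claim follows.

\medskip\noindent\emph{Step 3: signs at the roots.}
We evaluate the two sides of \eqref{eq:sturm} for $j=0$. Let $b_i$ be a root of
$\wt f$ of multiplicity $\mu$. Leibniz's rule, applied to
$f'h\equiv Q_0f+F_1$, gives
$$
F_1^{(e)}(t_i)\equiv0\quad(e<\mu-1),\qquad
F_1^{(\mu-1)}(t_i)\equiv f^{(\mu)}(t_i)\,h(t_i).
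$$
Here $h(t_i)$ is a signed product, as $\cD\subset\cT$. So
$\Ind_{b_i}(\wt F_1/\wt f)=[h(t_i)]$. Let $X$ be any set of indices such that
the $b_i$ with $i\in X$ list the roots of $\wt f$ without repetition. By
\eqref{eq:sturm} and \eqref{eq:tarski},
$$
\sum_{i\in X}[h(t_i)]=\sum_{f(a,b)=0}\sign h(a,b)\qquad
\text{for every }h\in\Prod(\cD).
$$
Each sum has at most $d$ terms, so Lemma \ref{lem:signdet} yields:
\begin{itemize}
\item[(C)] If $b_i$ is a root of $\wt f$ for some $f\in\cD$, then there is
$b\in\R$ with $\sign p(a,b)=[p(t_i)]$ for all $p\in\cD$.
\end{itemize}

\medskip\noindent\emph{Step 4: the point $t_0$.}
By (B), $\sigma(p)=[p(t_0)]=\sign\wt p(b_0)$ for all $p\in\cD$. Suppose first
that no $\wt f$ with $f\in\cD$ has a root less than or equal to $b_0$. Then
$\sigma(p)$ is the sign of $\wt p$ at $-\infty$. By (A), $\sigma$ holds at
$(a,b)$ for every sufficiently negative $b$.

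Otherwise, let $b_i$ be the largest such root, and take $b$ as in (C). If
$b_i=b_0$, we choose $i=0$, and $\sigma$ holds at $(a,b)$. If $b_i<b_0$, then
$\sigma(p)$ is the sign of $\wt p$ just to the right of $b_i$. By (B), this is
the first nonzero term of $[p(t_i)],[p'(t_i)],\dots$. Each derivative of $p$ is
in $\cD$ or is a constant, so by (C) this sequence is
$\sign p(a,b),\sign p'(a,b),\dots$. Its first nonzero term is the sign of
$p(a,y)$ just to the right of $b$. So $\sigma$ holds there.

In each case we contradict the hypothesis on $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:block}]
Since $2\Delta=2^{4\lambda+1}\le2^{2^{\lambda+2}}$, Lemma \ref{lem:leaf} refutes
every leaf at level $\lambda+2$. Consider a node $\cG$ whose children are
refuted at a level $\ell\ge\lambda+2$.

At a split, Lemma \ref{lem:cases} refutes $\cG$ at level $\ell+2$.

At an adjunction, Theorem \ref{th:root} applies to $\cG$ and $F^*$, since
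$c_F\in\cG_{\ne}$ and $\deg F^*\le\Delta$. If $\deg_yF^*$ is odd, it refutes
$\cG$ at level $\ell+3d+1$. Otherwise it refutes $(\cG,\ c_FF^*\le0)$ at that
level, and we substitute for $y$ a variable $t_i$ with $[F^*(t_i)]\ne[c_F]$.
The polynomial $-c_FF^*(t_i)$ is a product of two elements of $\cG_{\ge}$, or a
multiple of an element of $\cG_{=}$. So again $\cG$ is refuted at level
$\ell+3d+1$.

A branch has at most $3N^2$ splits and $N$ adjunctions. Hence the initial node
is refuted at level $\lambda+2+6N^2+(3d+1)N$, and Technical Lemma \ref{tl:one}
completes the proof.
\end{proof}

\subsection{Sign conditions on a family}

\begin{definition}
Let $\cP\subset\K[u][y]$ be a set of at most $s$ regular polynomials of degree
at most $d$. Let $\Der(\cP)$ consist of the elements of $\cP$ and their
nonconstant derivatives of all orders. For $p,q\in\cP$, possibly equal,
$\Der(\{p,q\})$ is a block, and we put
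$$
\Elim(\cP)=\bigcup_{p,q\in\cP}\cC\bigl(\Der(\{p,q\})\bigr)\subset\K[u].
$$
\end{definition}

Thus $\Der(\cP)$ has at most $sd$ elements. The set $\Elim(\cP)$ has at most
$s^22^{7\lambda^2}$ elements, of degree less than $2^{4\lambda}$.

\begin{theorem}[Elimination of one variable]\label{th:elim}
Let $\tau$ be the sign condition on $\Elim(\cP)$ which holds at a point
$a\in\R^{k-1}$. Let $\sigma$ be a sign condition on $\Der(\cP)$ which holds at
no point $(a,b)$. Then $(\tau,\sigma)$ is refuted at level $2^{8\lambda^2-1}$.
\end{theorem}

\begin{proof}
For $p\in\cP$, let $B_p$ be the set of $b\in\R$ such that the restriction of
$\sigma$ to $\Der(\{p\})$ holds at $(a,b)$. This set is convex. That is Thom's
lemma, and it follows by induction on the degree: $p(a,y)$ is monotone on the
convex set where its derivatives have the prescribed signs.

We now use Helly's theorem on a line. Suppose that there is a point
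$b_{pq}\in B_p\cap B_q$ for all $p,q\in\cP$. Let $b=\max_p\min_qb_{pq}$, the
maximum being attained at $p_0$. For every $p$ we have
$\min_qb_{pq}\le b\le b_{p_0p}$, and both bounds lie in $B_p$. So $b$ lies in
every $B_p$, contrary to the hypothesis.

Hence $B_p\cap B_q$ is empty for some $p,q$, and Theorem \ref{th:block} applies
to the block $\Der(\{p,q\})$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

We apply Theorem \ref{th:elim} to each variable in turn, and combine the cases
by Lemma \ref{lem:cases}. The letter $d$ denotes again the degree bound of
Theorems \ref{th:main} and \ref{th:17}.

\subsection{Positivstellensatz}

\begin{definition}
For integers $k,s\ge1$ and $\lambda\ge2$, put $\lambda_i=4^i\lambda$, $s_0=s$,
$s_{i+1}=s_i^2\,2^{7\lambda_i^2}$, and
$$
L(k,s,\lambda)=4(s_1+\dots+s_k)+2^{8\lambda_{k-1}^2-1}.
$$
\end{definition}

For $k\ge2$ we have $L(k,s,\lambda)=4s_1+L(k-1,s_1,4\lambda)$.

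\begin{Tlemma}\label{tl:two}
If $d\ge2$, then $L(k,s,\bit(d))\le s^{2^k}d^{16^k\bit(d)}$.
\end{Tlemma}

The proof is in Section \ref{sec:annex}.

\begin{proof}[Proof of Theorem \ref{th:main}]
We show by induction on $k$ that an unrealizable system $\cF$, with
$\#|\cF|\le s$ and degrees less than $2^\lambda$, is refuted at level
$L(k,s,\lambda)$. By Technical Lemma \ref{tl:two}, this gives the stated bound
for $d\ge2$.

By Example \ref{ex:trivial}, we may assume that the conditions on constants are
true, and discard them. Let $\cP$ contain one of $\pm P$ for each remaining
polynomial $P$ of $\cF$. As $\K$ is infinite, an invertible linear change of
variables makes all elements of $\cP$ regular in $y=x_k$. Such a change does
not affect the degrees of incompatibilities.

Let $\tau$ and $\sigma$ be any sign conditions on $\Elim(\cP)$ and $\Der(\cP)$.
We claim that $(\cF,\tau,\sigma)$ is refuted at level $L(k,s,\lambda)-4s_1$.
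There are three cases.
\begin{itemize}
\item If $\tau$ is unrealizable, we use the induction hypothesis with
$(k-1,s_1,4\lambda)$. When $k=1$, $\tau$ contains a false condition on a
constant, and we use Example \ref{ex:trivial} instead.
\item If $\tau$ holds at a point $a$, and $\sigma$ holds at no point $(a,b)$,
we use Theorem \ref{th:elim}.
\item If $\sigma$ holds at some point, then this point violates a condition of
$\cF$ on $\pm P$ for some $P\in\cP$. So does the sign $\sigma(P)$, and
$P^2-P^2=0$ is an incompatibility.
\end{itemize}
The sets $\Elim(\cP)$ and $\Der(\cP)$ have together at most $2s_1$ elements. We
remove the conditions on them one polynomial at a time by Lemma
\ref{lem:cases}, which raises the level by at most $4s_1$. This completes the
induction.

For $d\le1$, degree $2$ suffices, by Farkas' lemma \cite[Chapter 7]{Sch}, which
holds over any ordered field by Fourier--Motzkin elimination. Let
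$\Pi\subset\K^k$ be the solution set of the equations and weak inequalities of
$\cF$. Let $\Gamma$ be the set of combinations, with nonnegative coefficients
in $\K$, of $1$, the elements of $\cF_{\ge}$ and the elements of $\pm\cF_{=}$.
Farkas' lemma says that $-1\in\Gamma$ if $\Pi$ is empty, and that otherwise
$\Gamma$ contains every affine polynomial which is nonnegative on $\Pi$. In the
first case we have an incompatibility at once. In the second, the convex set
$\Pi$ is covered by the zero sets of the finitely many affine polynomials in
$\cF_{\ne}$, so one of them, say $Q$, vanishes on $\Pi$. Then $Q,-Q\in\Gamma$,
and $Q^2+Q\cdot(-Q)=0$ expands to an incompatibility of degree at most $2$.

Finally, the construction is effective. The proofs of Lemma \ref{lem:cases} and
Theorem \ref{th:root} are explicit. Any algorithm which decides the
realizability of sign conditions and returns algebraic sample points, such as
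that of \cite[Chapter 11]{BPR}, finds the points $a$ and the pairs $p,q$. The
proof of Lemma \ref{lem:leaf} applies the rule of signs to a finite list of
explicit congruences. So one of them violates the rule. We find it by
inspection, and the proof of Lemma \ref{lem:signs} turns it into an
incompatibility.
\end{proof}

\subsection{Hilbert's 17th problem}

\begin{proof}[Proof of Theorem \ref{th:17}]
We follow Stengle \cite{Ste}. The system $P<0$ is unrealizable. Theorem
\ref{th:main} with $s=1$ gives an incompatibility
$$
P^{2e}+N_1-N_2P=0,
$$
where $N_1,N_2$ are sums of squares with positive weights in $\K$. Let $\delta$
be the bound on its degree given by that theorem. Put $Q=P^{2e}+N_1=N_2P$. This
polynomial is positive wherever $P\ne0$, and
$$
P=\frac{N_2P^2(P^{2e}+N_1)}{Q^2}.
$$
The numerator expands to a weighted sum of squares, each of degree at most
$2\delta+d\le\delta^2$. Also $\deg Q^2\le2\delta\le\delta^2$, and $\delta^2$ is
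the stated bound.
\end{proof}

\begin{remark}\label{rem:compare}
The bound of \cite[Theorem 1.4.4]{LPR} is $2^{2^M}$ with $M=2^{d^{4^k}}$. For
$d\ge4$ we have
$$
\log_2\bigl(d^{16^k\bit(d)}\bigr)<16^kd^2\le d^{2k+2}\le d^{4^k},
$$
so $1+d^{16^k\bit(d)}\le M$, and Theorem \ref{th:17} implies that bound. A
nonnegative polynomial of degree less than $4$ has degree at most $2$.
Completing squares then gives a representation with $Q=1$ and
$\deg P_i^2\le2$.
\end{remark}

\section{Annex}\label{sec:annex}

It remains to check the numerical inequalities.

\begin{proof}[Proof of Technical Lemma \ref{tl:one}]
Recall that $d=2^\lambda-1$, so that $d(d+2)<4^\lambda$. We have
$2(\lambda d+d-1)\le4^\lambda$: this is an equality for $\lambda=2$, and it
follows from $2(\lambda+1)\le2^\lambda$ for $\lambda\ge3$. This proves item 1.

For the other items we use $(4d+1)^\lambda\le2^{\lambda^2+2\lambda}$ and
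$10\lambda+4\le6\lambda^2$. The left side of item 2 is at most
$2^{\lambda^2+10\lambda+1}\le2^{7\lambda^2}$. Since
$N\le2^{\lambda^2+5\lambda}$, the left side of item 3 is at most
$8N^2\le2^{2\lambda^2+10\lambda+3}\le2^{8\lambda^2-1}$.
\end{proof}

\begin{proof}[Proof of Technical Lemma \ref{tl:two}]
Let $\lambda=\bit(d)\ge2$ and $Y=s^{2^k}2^{16^k\lambda^2/2}$. By induction,
$$
s_i=s^{2^i}\,2^{(16^i-2^i)\lambda^2/2}.
$$
Since $s_{i+1}\ge2s_i$ and $2^k\lambda^2/2\ge4$, we get
$4(s_1+\dots+s_k)\le8s_k\le Y/2$. Since $8\lambda_{k-1}^2=16^k\lambda^2/2$, the
last term of $L(k,s,\lambda)$ is also at most $Y/2$. Finally
$2^{\lambda/2}\le2^{\lambda-1}\le d$, so $Y\le s^{2^k}d^{16^k\lambda}$.
\end{proof}

\end{document}
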